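# Strongly positive curvature on connected sums of rank one symmetric spaces with homotopy spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bettiol and Mendes proved that the connected sum of two compact rank one symmetric spaces has strongly nonnegative curvature. We extend this to exotic smooth structures, and obtain strongly *positive* curvature when one summand is a homotopy sphere from a large subgroup of $\Theta_d$. In particular, the Cayley plane, an exotic $\mathbb CP^4$, an exotic $\mathbb CP^5$, and exotic real projective spaces in infinitely many dimensions have strongly positive curvature. An exotic $\mathbb CP^6\#\overline{\mathbb CP}{}^6$ has strongly nonnegative curvature.

## 1. Introduction

A metric has *strongly positive* (*strongly nonnegative*) curvature if, at each point, its curvature operator becomes positive definite (semidefinite) after adding a 4-form. This implies $\sec>0$ ($\sec\ge0$). We write CROSS for compact rank one symmetric space.

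### Previously known results

* Cheeger [Ch] proved that the connected sum of two CROSSes has $\sec\ge0$. Bettiol and Mendes [BM2, Theorem A] improved this to strongly nonnegative curvature, and did the same for all other examples then known.
* Every CROSS except the Cayley plane $\mathbb OP^2$ has strongly positive curvature. No homogeneous metric on $\mathbb OP^2$ does, and the existence of an inhomogeneous one was left open [BM1].
* He, Liu and Yau [HLY] constructed positive curvature on all homotopy 7-spheres. Deng, Hu and Zhang [DHZ] and Galaz-García [GG1, GG2], among others, extended their method. It now gives exotic spheres in infinitely many dimensions.
* Liu, Liu and Yau [LLY] obtained strongly positive curvature on each of the spheres $\Sigma_{\rho,a,b}$ defined below.

The last two items concern homotopy spheres only, and treat one representation $\rho$ at a time. To my knowledge, no exotic complex projective space was known to admit even $\sec\ge0$. The same holds for exotic connected sums of two simply connected nonspherical CROSSes.

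### New results

Let $d\ge7$ and let $g_0$ be the unit round metric on $S^{d-1}$. For $\varphi\in\mathrm{Diff}^+(S^{d-1})$, let $\Sigma_\varphi\in\Theta_d$ be the associated twisted sphere. Call $\varphi$ *admissible* if $g_0$ and $\varphi^*g_0$ are joined by a path of strongly positively curved metrics. The admissible maps form the stabilizer of a path component. Hence
$$\Theta_d^+=\{\Sigma_\varphi:\varphi\text{ admissible}\}$$
is a subgroup of $\Theta_d$.

**Theorem 1.** *Let $\Sigma\in\Theta_d^+$.*

*(a) For every CROSS $M^d$, the manifold $M\#\Sigma$ has a metric of strongly positive curvature.*

*(b) Let $\mathbb K=\mathbb C$ or $\mathbb H$, $k=\dim_{\mathbb R}\mathbb K$ and $d=km$. Let $L=S^{k-1}$ be the group of unit elements. The Hopf $L$-bundle $P\to\mathbb KP^m\#\Sigma$ has an $L$-invariant metric of strongly positive curvature.*

*(c) The manifolds $P\times_LS^k$ and $P\times_L\mathbb RP^k$ have strongly nonnegative curvature. They are homeomorphic to $\mathbb KP^{m+1}\#\overline{\mathbb KP}{}^{m+1}$ and $\mathbb KP^{m+1}\#\mathbb RP^{d+k}$, respectively.*

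The second theorem shows that $\Theta_d^+$ is large. Let $\rho:S^3\to SO(d)$ be a representation. Let $a,b:S^{d-1}\to S^3$ be smooth maps with
$$a(\rho(q)x)=q\,a(x)\,q^{-1},\qquad b(\rho(q)x)=b(x).$$
Then $\varphi(x)=\rho\big(b(x)a(x)^{-1}\big)x$ is a diffeomorphism. Its twisted sphere is denoted $\Sigma_{\rho,a,b}$.

**Theorem 2.** *If $\rho$ has a nonzero fixed vector, then $\Sigma_{\rho,a,b}\in\Theta_d^+$.*

**Corollary 3.**

1. *$\mathbb OP^2$ has a metric of strongly positive curvature.*
2. *There are strongly positively curved manifolds homeomorphic but not diffeomorphic to $\mathbb CP^4$ and to $\mathbb CP^5$.*
3. *The same holds for $\mathbb RP^7$, and for $\mathbb RP^{4m-1}$ whenever $m\ge6$ and $32\nmid m$.*
4. *There are strongly nonnegatively curved manifolds homeomorphic but not diffeomorphic to $\mathbb CP^6\#\overline{\mathbb CP}{}^6$ and to $\mathbb CP^6\#\mathbb RP^{12}$.*
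5. *All connected sums of spheres from Theorem 2, even for different representations, have strongly positive curvature. In dimension 15 this gives at least 2032 oriented homotopy spheres, compared with the 1017 listed in [LLY].*

We do not claim positive curvature on a connected sum of two nonspherical CROSSes.

The proof of Theorem 2 uses the two curvature estimates of [HLY], in the operator form of [LLY]. We apply them one dimension lower, to produce a *path* of metrics on the equator. Such a path yields a convex disk with round boundary and exotic boundary identification, which can be inserted into a projective space. The neck and gluing arguments follow ideas of Perelman [Pe] for Ricci curvature. All curvature estimates are proved below.

## 2. Preliminaries

We regard curvature as a quadratic form $R(\beta)$ on bivectors, equal to $|\beta|^2$ on the unit sphere. Write $Q\equiv Q'$ if $Q-Q'$ is a 4-form. Write $Q\succeq F$ if there is a 4-form $\omega$ with $(Q+\omega)(\beta)\ge F(\beta)$ for all $\beta$. Strong positivity is an open convex condition on $R$. We use the following standard formulas; see [Be, Chapters 1 and 9] and [BM1].

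**Submersions.** Consider a Riemannian submersion with base $B$, horizontal and vertical spaces $H,V$, and O'Neill tensor $A$. Then
$$R_B(\beta)\equiv R(\beta)+3|A\beta|^2\qquad(\beta\in\Lambda^2H).\tag{1}$$
So $B$ is strongly positive if $R|_{\Lambda^2H}$ is, and likewise for strong nonnegativity. We decompose bivectors as
$$\beta=\beta_H+\beta_M+\beta_V\in\Lambda^2H\oplus(H\wedge V)\oplus\Lambda^2V.$$

Suppose the fibres $F$ are totally geodesic. For basic $X,Y$ and vertical $U,W$, put $E=E(X,Y,U,W)=\langle\nabla_U(A_XY),W\rangle$. This is skew in $X,Y$ and in $U,W$. Scale lengths in the fibres by a constant $r$. In orthonormal frames, the new curvature satisfies
$$\begin{aligned}
R(X\wedge U,Y\wedge W)&=E+r^2\langle A_XW,A_YU\rangle,\\
R(X\wedge Y,U\wedge W)&=2E+r^2\big(\langle A_XW,A_YU\rangle-\langle A_XU,A_YW\rangle\big).
\end{aligned}\tag{2}$$
The remaining blocks are:

* $\equiv R_B-3r^2|A\beta_H|^2$ on $\Lambda^2H$;
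* $r^{-2}R_F$ on $\Lambda^2V$;
* $r$ times a horizontal derivative of $A$, between $\Lambda^2H$ and $H\wedge V$;
* zero between $H\wedge V$ and $\Lambda^2V$.

The tensor $E$ defines a 4-form. Adding $c$ times this form subtracts $cE$ from the first line of (2) and adds $cE$ to the second.

**Hypersurfaces.** For $dt^2+g_t$, put $S=\frac12g_t^{-1}g_t'$. For a vector $Z$ and a bivector $\gamma$ tangent to a slice,
$$R(\partial_t\wedge Z+\gamma)=R_{g_t}(\gamma)-\langle(\Lambda^2S)\gamma,\gamma\rangle-2\langle d^\nabla S(\gamma),Z\rangle-\tfrac12g_t''(Z,Z)+|SZ|^2.\tag{3}$$
The last two terms sum to $-\langle(S'+S^2)Z,Z\rangle$. Shape operators of boundaries use the outward normal, so they are positive for Euclidean balls.

**Warped products.** The curvature of $g_B+r^2g_{S^j}$ is block diagonal, with blocks
$$R_B,\qquad -r^{-1}\operatorname{Hess}r\otimes\mathrm{Id},\qquad r^{-2}(1-|\nabla r|^2)\,\mathrm{Id}.\tag{4}$$

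**Conformal changes.** For a symmetric endomorphism $T$ with eigenvalues $t_i$, let $D_T$ be the induced form on bivectors, with eigenvalues $t_i+t_j$. Then
$$e^{-2u}R_{e^{2u}g}=R_g-D_T,\qquad T=\operatorname{Hess}u-du^2+\tfrac12|du|^2g.\tag{5}$$

The next two lemmas are versions of [LLY, Theorem B and Proposition 2.1]. We include short proofs.

**Lemma 4 (gluing).** *Let two compact strongly positively curved manifolds be glued by an isometry of their boundaries. If the sum of the shape operators is positive definite, the union has a smooth strongly positively curved metric. The construction preserves compatible isometric group actions.*

*Proof.* In Fermi coordinates the metric is $dt^2+g_t$, with $g_t$ continuous and smooth on each side of $t=0$. Let $S^\pm,R^\pm$ be the one-sided limits. By hypothesis $\Delta=S^--S^+>0$.

Convolve $g_t$ in $t$ with an even mollifier $\chi_\varepsilon$, supported in $[-\varepsilon,\varepsilon]$ and nonincreasing in $|t|$. On $|t|\ge\varepsilon$ the change tends to zero in $C^2$. So strong positivity persists there, and a fixed cutoff returns us to the original metric.

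For $|t|\le\varepsilon$, put $\theta=\int_{-\infty}^t\chi_\varepsilon$. Up to errors $o(1)$, the new shape operator is $(1-\theta)S^-+\theta S^+$. The new $\frac12g''$ is the corresponding convex combination minus $\chi_\varepsilon\langle\Delta\cdot,\cdot\rangle$. By (3), the curvature on $\beta=\partial_t\wedge Z+\gamma$ is
$$(1-\theta)R^-(\beta)+\theta R^+(\beta)+\theta(1-\theta)\big(\langle(\Lambda^2\Delta)\gamma,\gamma\rangle-|\Delta Z|^2\big)+\chi_\varepsilon\langle\Delta Z,Z\rangle+o(1)|\beta|^2.$$
Since $\theta(1-\theta)\le\varepsilon\chi_\varepsilon$, the terms involving $\Delta$ have nonnegative sum for small $\varepsilon$. The sum of the first two terms is uniformly strongly positive. ∎

**Lemma 5 (small fibres).** *Let $(B,g)$ be a closed ball in a unit sphere of dimension at least 2. Let $\nabla^s$, $s\in[0,1]$, be a smooth family of metric connections on a Euclidean vector bundle over $B$. There is $C>0$ with the following property. If $\operatorname{Hess}w\le-Cg$, then for all sufficiently small $\varepsilon$ and all $s$, the connection metric on the sphere bundle with fibre radius $\varepsilon e^{\varepsilon^2w}$ is strongly positive.*

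*Proof.* Put $u=\varepsilon^2w$. The metric is $e^{2u}\tilde g$, where $\tilde g$ has base metric $e^{-2u}g$ and totally geodesic fibres of radius $\varepsilon$. Adding the 4-form $E$ in (2) gives
$$R_{\tilde g}\succeq\tfrac12|\beta_H|^2-C_0\varepsilon^2|\beta_M|^2+\varepsilon^{-2}|\beta_V|^2-C_0|\beta_H||\beta_V|-C_0\varepsilon|\beta_H||\beta_M|.$$
Since $e^{-2u}g\to g$ smoothly, $C_0$ can be chosen independently of $w$, provided $\varepsilon$ is small depending on $w$.

The Hessian of $u$ on the total space has vertical block zero and mixed block $\langle A_X\nabla u,U\rangle=O(\varepsilon^3)$. So in (5) we have $T=(\varepsilon^2\operatorname{Hess}_gw\oplus0)+O(\varepsilon^3)$, and
$$-D_T\ge C\varepsilon^2|\beta_M|^2-O(\varepsilon^3)|\beta|^2.$$
Young's inequality now gives
$$R_{\tilde g}-D_T\succeq\tfrac14|\beta_H|^2+(C-C_0-2C_0^2)\varepsilon^2|\beta_M|^2+(\varepsilon^{-2}-2C_0^2)|\beta_V|^2-O(\varepsilon^3)|\beta|^2.$$
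Take $C=C_0+2C_0^2+1$. ∎

## 3. Proof of Theorem 2

Let $N=S^{d-1}$ and let $p\in N$ be a fixed point. Let $B$ be the closed ball of radius $\pi/4$ about $-p$.

By sliding along meridians, the identity of $N$ is equivariantly homotopic to a map sending a neighbourhood of $\overline{N\setminus B}$ to $p$. Precomposing $a,b$ with this homotopy changes $\varphi$ by an isotopy, which does not affect admissibility. So assume that $a,b$ are constant near $\overline{N\setminus B}$.

Let $S^3$ act freely on $N\times S^3$ by $q\star(x,v)=(\rho(q)x,qv)$. The quotient map to $N$ is $(x,v)\mapsto\rho(v)^{-1}x$. The map
$$\Phi(x,v)=(x,\,a(x)\,v\,b(x)^{-1})$$
commutes with $\star$ and induces $\varphi$ on the quotient.

Let $\nabla^0$ be the trivial connection on $N\times\mathbb H$, and put $\nabla^s=(1-s)\nabla^0+s\,\Phi^*\nabla^0$. These metric connections are $\star$-invariant and equal $\nabla^0$ outside $B$. Let $C$ be their constant from Lemma 5, and put $C_1=\sqrt2\,C$.

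**Step 1: a long metric on $N$.** The group acts on the unit sphere $S^{d-2}\subset p^\perp$. Let $\kappa$ bound the lengths of the action fields of unit vectors in $\operatorname{Im}\mathbb H$.

For small $\delta>0$, put $t_1=\delta\arccos\delta>\delta$. Choose $\ell$ large and a smooth $h:[0,\ell]\to[0,1]$ such that $h''<0$ on $(0,\ell)$ and
$$h=\delta\sin(t/\delta)\ \text{ on }[0,t_1],\qquad h=\sin(\ell-t)\ \text{ on }[\ell-\tfrac\pi4,\ell].$$
Such an $h$ rises slowly after $t_1$ to a maximum between $\sin\frac\pi4$ and $1$, and then turns down. Regard $g_h=dt^2+h^2g_{S^{d-2}}$ as a rotationally symmetric metric on $N$, with $t=0$ at $p$, which agrees with $g_0$ on $B$.

Choose a smooth function $w(t)$, constant near $0$, with
$$0\le w'\le C_1,\qquad w''\le 2C_1/\delta\ \text{ on }[0,\delta],\qquad w''\le0\ \text{ on }[\delta,\ell],$$
and with $w=C_1\cos(\ell-t)$ on $B$. Then $\operatorname{Hess}w\le-Cg_0$ on $B$.

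Write $x_+=\max(x,0)$. For small $\delta$, we claim that on all of $N$
$$-\frac{h''}h>\kappa^2h^2(w'')_+,\qquad\frac{1-h'^2}{h^2}>2\kappa^2h\,(h'w')_+.\tag{6}$$
On $[0,t_1]$, both left sides equal $\delta^{-2}$ and both right sides are at most $2\kappa^2C_1\delta$. For $t\ge t_1$, the first right side vanishes. The second vanishes unless $0<h'\le\delta$. In that case it is at most $2\kappa^2C_1\delta$, while the left side is at least $1-\delta^2$. This proves (6). Fix such a $\delta$.

**Step 2: quotient metrics.** For $\sigma\in[0,1]$, give $N\times S^3$ the metric
$$g_h+r^2g_{S^3},\qquad r=\varepsilon e^{\sigma\varepsilon^2w}.$$
Away from the poles, the $\star$-horizontal space is spanned by $\partial_t$ and the graph of a linear map $T:TS^{d-2}\to TS^3$ with $\|T\|\le\kappa h/r$. A horizontal bivector is therefore the lift of some $\partial_t\wedge Z+\gamma$. By (4), its curvature is
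$$-\frac{h''}h|Z|^2-\frac{r''}r|TZ|^2+\frac{1-h'^2}{h^2}|\gamma|^2-\frac{h'r'}{hr}|\gamma_M|^2+\frac{1-r'^2}{r^2}|(\Lambda^2T)\gamma|^2.\tag{7}$$
Here $\gamma_M$ is the mixed part of the lift of $\gamma$. A singular value decomposition of $T$ gives $|\gamma_M|^2\le2\|T\|^2|\gamma|^2$.

We have $r'/r=\sigma\varepsilon^2w'$, $r''/r=\sigma\varepsilon^2w''+O(\varepsilon^4)$ and $\varepsilon^2/r^2=1+O(\varepsilon^2)$. Hence (6) makes (7) positive definite for small $\varepsilon$, uniformly in $\sigma$. At the poles, the horizontal space is $TN$ and positivity is clear.

By (1), the quotient metrics $\hat g_\sigma$ on $N$ are strongly positive. Fix $\varepsilon$ small enough for this and for Lemma 5.

**Step 3: the path.** We first join $g_0$ to $\hat g_1$ through strongly positive metrics.

* Join $g_0$ to $g_h$: rescale and reparametrize so that $\ell=\pi$, then interpolate the warping functions linearly. The curvature operator stays positive.
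* Join $g_h$ to $\hat g_0$ by the Cheeger deformation. This is the quotient of $g_h+r^2g_{S^3}$, with the constant $r$ decreasing from $\infty$ to $\varepsilon$. Formula (7) is positive definite for every constant $r$.
* Join $\hat g_0$ to $\hat g_1$ by Step 2.

Now take the connection metrics on $N\times S^3$ with base $g_h$, fibre radius $\varepsilon e^{\varepsilon^2w}$ and connection $\nabla^s$. They are $\star$-invariant. Over $B$ they are strongly positive by Lemma 5. Outside $B$ they equal the metric of Step 2 with $\sigma=1$. So all their quotients are strongly positive.

The metric for $s=1$ is the pullback by $\Phi$ of the metric for $s=0$. Thus the quotients join $\hat g_1$ to $\varphi^*\hat g_1$. Finally, the pullback of the first path joins $\varphi^*\hat g_1$ to $\varphi^*g_0$. ∎

## 4. Convex disks

**Proposition 6.** *Let $\varphi$ be admissible. Then $D^d$ has a strongly positively curved metric $g_D$ with boundary metric $\varphi^*g_0$ and boundary shape operator $\nu\,\mathrm{Id}$, for some $\nu>0$. It also has a smooth function $\varrho$ with $\operatorname{Hess}\varrho>0$ and $\varrho|_{\partial D}=0$.*

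*Proof.* Choose a smooth strongly positive path $g_s$, $s\in[0,1]$, from $g_0$ to $\varphi^*g_0$, constant near its ends. By compactness, $R_{g_s}\succeq c|\gamma|^2$ for some $c>0$. On $[1,e^{1/\delta}]\times S^{d-1}$ consider
$$dt^2+f(t)^2g_{\delta\log t},\qquad f=\varepsilon\sqrt t.$$
Its slices have shape operator $S=\frac1{2t}(\mathrm{Id}+\delta\,g_s^{-1}\partial_sg_s)$. With constants depending only on the path,
$$-(S'+S^2)=\frac{\mathrm{Id}+O(\delta)}{4t^2},\qquad|d^\nabla S|=O\Big(\frac\delta{tf}\Big),\qquad|\Lambda^2S|=O(t^{-2}).$$
Since $f/t\le\varepsilon$, formula (3) gives
$$R\succeq(c-C\varepsilon^2)\frac{|\gamma|^2}{f^2}-C\delta\,\frac{|\gamma|}f\,\frac{|Z|}t+\Big(\frac14-C\delta\Big)\frac{|Z|^2}{t^2}.$$
For small $\delta$ and $\varepsilon$ this is positive definite, and $S>0$.

Near $t=1$ the metric is rotationally symmetric, with $f''<0$ and $0<f'<1$. Extend $f$ to an interval $[t_0,1]$, keeping these inequalities for $t>t_0$, so that $f=\sin(t-t_0)$ near $t_0$. This closes the disk smoothly, with positive curvature operator on the added part.

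All slices have $S>0$, so $(t-t_0)^2$ has positive definite Hessian. Subtract its boundary value to obtain $\varrho$. The boundary is umbilic because the path is constant near $s=1$. Finally, rescale so that the boundary metric is $\varphi^*g_0$. ∎

Replacing a ball in $M$ by $D^d$, attached by $\varphi$, gives $M\#(\pm\Sigma_\varphi)$. The sign is immaterial because $\Theta_d^+$ is a group. By Lemma 4 and Proposition 6, Theorem 1(a) therefore holds for every $M$ with the following property.

> $(*)$ For every $\eta>0$, the complement of a ball in $M$ has a strongly positively curved metric with boundary $(S^{d-1},g_0)$ and shape operator $>-\eta$.

For $S^d$, a hemisphere shows $(*)$. For $\mathbb RP^d$, remove a metric ball of radius close to $\pi/2$ and rescale. Section 5 treats $\mathbb CP^m$ and $\mathbb HP^m$ directly, and Section 6 proves $(*)$ for $\mathbb OP^2$.

## 5. Complex and quaternionic projective spaces

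Let $\varphi$ be admissible, and view $S^{d-1}\subset\mathbb K^m$ and $D^k\subset\mathbb K$. The Hopf bundle over $\mathbb KP^m\#(\pm\Sigma_\varphi)$ is
$$P=(D^k\times S^{d-1})\cup(D^d\times L).$$
Here $(y,u)\in\partial D^d\times L$ is identified with $(u,\varphi(y)u)$. The group $L$ acts by right multiplication on both factors of the first piece, and on the factor $L$ of the second. For $\varphi=\mathrm{id}$ this is the usual Hopf bundle. Coning off $\varphi$ shows that $P$ is equivariantly homeomorphic to $S^{d+k-1}$.

**The first piece.** Give $D^k$ the metric $dt^2+\sin^2t\,g_L$, $0\le t\le\pi/4$. Away from the centre, $D^k\times\mathbb K^m$ has an $L$-invariant flat metric connection whose parallel sections are $(t,u)\mapsto yu$, for $y\in\mathbb K^m$. Use a radial cutoff to interpolate between this connection near the boundary and the trivial connection near the centre.

Apply Lemma 5 with $w=\sqrt2\,C\cos t$. For small $\varepsilon$, we obtain an $L$-invariant strongly positive metric on $D^k\times S^{d-1}$. Near the boundary, in the coordinates $(t,u,y)$, it equals
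$$dt^2+\sin^2t\,g_L+r(t)^2g_0,\qquad r=\varepsilon e^{\varepsilon^2w}.$$
Put $r_0=r(\pi/4)$. The boundary metric is $\frac12g_L+r_0^2g_0$. The shape operator is $1$ along $L$ and $-C\varepsilon^2$ along $S^{d-1}$. Fix $\varepsilon$ so small that $\nu/r_0>C\varepsilon^2$, with $\nu$ from Proposition 6.

**The second piece.** Give $D^d\times L$ the metric
$$r_0^2g_D+\tfrac12(1-\tau\varrho)^2g_L.$$
By (4), it is strongly positive for small $\tau>0$. Its boundary metric matches that of the first piece under the gluing map. Its shape operator is $\nu/r_0$ along $S^{d-1}$ and $O(\tau)$ along $L$.

For small $\tau$, Lemma 4 applies equivariantly. This proves Theorem 1(b). By (1), the quotient $P/L$ is strongly positive, which proves (a) for $\mathbb KP^m$.

For (c), let $L$ act linearly on $S^k\subset\mathbb K\oplus\mathbb R$, and hence on $\mathbb RP^k$. The products with $P$ are strongly nonnegative, and so are their quotients by (1).

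For the standard $P$, the space $P\times_LS^k$ is the double of the Hopf disk bundle, and that disk bundle is $\mathbb KP^{m+1}$ minus a ball. The space $P\times_L\mathbb RP^k$ is the same disk bundle with antipodal boundary points identified. This gives the stated homeomorphism types. ∎

## 6. The Cayley plane

Consider the Hopf fibration $S^7\to S^{15}\to S^8(\frac12)$. Let $R_\lambda$ be the curvature of the Berger metric $g_H+\lambda g_V$. These metrics were studied in [BM1]; we need a quantitative estimate.

**Lemma 7.** *There is $c\in(0,1)$ such that, for each $\lambda\in(0,1]$ and some $p_\lambda>0$,*
$$R_\lambda\succeq c|\beta_H|^2+p_\lambda|\beta_M|^2+\lambda^{-1}\max\{c,\,1-144\lambda\}\,|\beta_V|^2.$$

*Proof.* Put $J_UX=A_XU$, a skew endomorphism of $H$. Since $R_1$ is the identity, the block between $\Lambda^2H$ and $H\wedge V$ vanishes, and (2) gives
$$\langle J_WX,J_UY\rangle=\langle X,Y\rangle\langle U,W\rangle-E(X,Y,U,W).$$
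So an orthonormal basis $e_i$ of $V$ yields anticommuting complex structures $J_1,\dots,J_7$ on $H\cong\mathbb R^8$. Moreover $E(X,Y,e_i,e_j)=\langle J_iJ_jX,Y\rangle$ for $i\ne j$.

The 2-forms of the $J_i$ and of the $J_iJ_j$, $i<j$, form an orthogonal basis of $\Lambda^2H$, and each has norm 2. Write $\beta_H=\beta'+\beta''$ for the resulting splitting $28=7+21$. Then
$$|A\beta_H|^2=4|\beta'|^2,\qquad|E(\beta_H,\beta_V)|\le2|\beta''||\beta_V|.$$
The base has curvature 4, so (1) gives $4|\beta_H|^2\equiv|\beta_H|^2+12|\beta'|^2$. Hence
$$|\beta_H|^2\equiv4|\beta'|^2\equiv\tfrac43|\beta''|^2.\tag{8}$$
In particular, the $\Lambda^2H$ block of $R_\lambda$ is $\equiv(4-3\lambda)|\beta_H|^2$.

The two lines of (2) are now $\lambda\langle X,Y\rangle\langle U,W\rangle+(1-\lambda)E$ and $2(1-\lambda)E$. For $\theta\in[0,1)$, add the 4-form $(1-\lambda-\theta\lambda)E$. The two lines become
$$\lambda(1-\theta)\langle X,Y\rangle\langle U,W\rangle+\lambda\theta\langle J_UX,J_WY\rangle\qquad\text{and}\qquad\mu E,$$
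where $\mu=3-3\lambda-\theta\lambda$. The form $\langle J_UX,J_WY\rangle$ is positive semidefinite on $H\wedge V$. Therefore
$$R_\lambda\succeq(4-3\lambda)|\beta_H|^2+\lambda(1-\theta)|\beta_M|^2+\lambda^{-1}|\beta_V|^2-4|\mu||\beta''||\beta_V|.\tag{9}$$

By (8), we may replace $|\beta_H|^2$ by $s|\beta_H|^2+\frac43(1-s)|\beta''|^2$ with $s>0$ small. So $R_\lambda$ is strongly positive whenever
$$4-3\lambda>3\lambda\mu^2.$$
If $\lambda>\frac34$, take $\theta=3(1-\lambda)/\lambda$, so that $\mu=0$. If $\lambda\le\frac34$, put $x=\lambda-\frac12\in(-\frac12,\frac14]$. Then
$$4-3\lambda-3\lambda(3-4\lambda)^2=1+6x-48x^3\ge1-\tfrac4{\sqrt{24}}>0,$$
so any $\theta$ close to 1 works. Thus every $R_\lambda$ is strongly positive, and compactness proves the lemma on $[\frac1{144},1]$.

For $\lambda\le\frac1{144}$, take $\theta=0$ in (9). Young's inequality gives
$$R_\lambda\succeq\tfrac12|\beta_H|^2+\lambda|\beta_M|^2+(\lambda^{-1}-72)|\beta_V|^2,$$
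which suffices. ∎

**Proposition 8.** *$\mathbb OP^2$ satisfies $(*)$.*

*Proof.* The complement of a ball is the disk bundle of the Hopf fibration. For a constant $\Lambda>0$, let $f$ solve
$$f'=e^{-\Lambda f^2},\qquad f(0)=0,$$
and define $\ell$ by $f(\ell)=1$. The function $f$ is odd, $f'(0)=1$, and $-f''/f=2\Lambda f'^2$. So
$$g=dt^2+g_H+f(t)^2g_V,\qquad0\le t\le\ell,$$
is a smooth connection metric on the disk bundle, with unit round boundary.

*Curvature for $t>0$.* Here $S$ is $f'/f$ times the projection onto $V$. In orthonormal frames, with $A$ the tensor of the round fibration,
$$d^\nabla S(X,Y)=-2f'A_XY,\qquad d^\nabla S(X,U)=f'A_XU,\qquad d^\nabla S(U,W)=0.$$
Since $\langle A_XU,Y\rangle$ is skew in $X,Y$, a 4-form cancels the block between $H\wedge V$ and $\partial_t\wedge H$. The only other block this form changes is the one between $\Lambda^2H$ and $\partial_t\wedge V$.

Let $Z_V$ be the $V$-component of $Z$. By (3) and Lemma 7 with $\lambda=f^2$,
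$$\begin{aligned}
R(\partial_t\wedge Z+\beta)\succeq{}&c|\beta_H|^2-C_2f'|\beta_H||Z_V|+2\Lambda f'^2|Z_V|^2+p_\lambda|\beta_M|^2\\
&+\lambda^{-1}\big(\max\{c,1-144\lambda\}-e^{-2\Lambda\lambda}\big)|\beta_V|^2,
\end{aligned}$$
with $C_2$ independent of $\Lambda$. Choose $\Lambda$ so that $8c\Lambda>C_2^2$ and $e^{-2\Lambda(1-c)/144}<c$. By convexity of the exponential, the last coefficient is then positive for all $\lambda\in(0,1]$. So a modification of $R$ is positive semidefinite, with kernel contained in $\partial_t\wedge H$.

*Curvature at $t=0$.* Apply (2) to the disk bundle itself, whose vertical space we call $\mathcal V$. Its O'Neill tensor vanishes along the zero section, and so do the horizontal derivatives of that tensor. There the tensor $E$ depends only on the connection, and the fibre has curvature $2\Lambda$. Hence
$$R\equiv4|\beta_H|^2+2\Lambda|\beta_{\mathcal V}|^2+6E(\beta_H,\beta_{\mathcal V}).$$
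For large $\Lambda$ this is positive semidefinite with kernel $H\wedge\mathcal V$. Fix $\Lambda$ satisfying all these conditions.

*Removing the kernel.* The Hessian of $t^2/2$ has eigenvalue $1$ on $\partial_t$, eigenvalue $tf'/f$ on $V$, and eigenvalue $0$ on $H$. At $t=0$ it is the projection onto $\mathcal V$. So $D=D_{\operatorname{Hess}(t^2/2)}$ is positive definite on the kernels above.

At each point, $R+\eta_0D$ is therefore strongly positive for some $\eta_0>0$, and it remains so nearby. For $0<\eta\le\eta_0$,
$$R+\eta D=(1-\eta/\eta_0)R+(\eta/\eta_0)(R+\eta_0D).$$
Since $R\succeq0$, a finite cover gives $c'>0$ such that $R+\eta D\succeq c'\eta|\cdot|^2$ everywhere, for all small $\eta$.

By (5), the curvature of $e^{-\eta t^2}g$ is a positive multiple of $R+\eta D+O(\eta^2)$. It is thus strongly positive for small $\eta$. The boundary is round. After rescaling it to unit radius, its shape operator is at least $-\eta\ell$. Letting $\eta\to0$ proves $(*)$. ∎

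This completes the proof of Theorem 1.

## 7. Proof of Corollary 3

We use the following known realizations of homotopy spheres in the form $\Sigma_{\rho,a,b}$. Each representation has a nonzero fixed vector, so all these spheres lie in $\Theta^+_d$ by Theorem 2.

* Every element of $\Theta_7\cong\mathbb Z/28$, for conjugation on $\operatorname{Im}\mathbb H\oplus\mathbb H$ ([DPR]; see [GG2, §1]).
* The exotic 8-sphere, and a 10-sphere of order three [Sp]. These are pulled back from the Gromoll–Meyer construction. Both representations contain a summand $\mathbb H$ with the conjugation action.
* The image of the plumbing pairing $\sigma_{p,3}$ for $p\ge5$, for the representation $\mathbb R^{p-4}\oplus\mathbb H^2$ [LLY, Theorem C].
* The $(4m-1)$-spheres of [GG2], for the representation $\mathbb R^3\oplus\mathbb H^{m-1}$.

Recall also that $M\#\Sigma$ is always homeomorphic to $M$.

**Part 1.** Take $\Sigma=S^{16}$ in Theorem 1(a).

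**Part 2.** Kawakubo [Ka] proved that the inertia group of $\mathbb CP^n$ is trivial for $n\le8$. So $\mathbb CP^4\#\Sigma^8$ and $\mathbb CP^5\#\Sigma^{10}$ have no orientation-preserving diffeomorphism to the standard spaces. An orientation-reversing one is excluded by the signature in the first case, and by composing with complex conjugation in the second.

**Part 3.** For odd $d$, the universal cover of $\mathbb RP^d\#\Sigma$ is $\Sigma\#\Sigma$. So we need $\Sigma\in\Theta_d^+$ with $2\Sigma\ne0$. This is clear for $d=7$.

For $d=4m-1$ with $m\ge6$, [GG2, §1] gives such a realized sphere with Eells–Kuiper invariant $k_0r_{m-1}\in\mathbb Q/\mathbb Z$, where $k_0\in\mathbb Z$ and the 2-adic valuations satisfy
$$v_2(k_0)\le2m-7,\qquad v_2(r_{m-1})\le-(2m-1-v_2(m)).$$
If $v_2(m)\le4$, this invariant has order divisible by 4. Hence $2\Sigma\neq0$.

**Part 5.** The first assertion holds because $\Theta_d^+$ is a group. In dimension 15, the sphere of [GG2] has Eells–Kuiper invariant $\pm180/12192$, which has order 1016. The plumbing sphere of [LLY, Corollary 1.2] is nontrivial and has invariant zero. Both lie in $\Theta_{15}^+$, so $|\Theta_{15}^+|\ge2032$.

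**Part 4.** Let $\Sigma\in\Theta_{10}^+$ have order three. Put $B=\mathbb CP^5\#\Sigma$ and $X=P\times_{S^1}S^2$, a bundle over $B$. Let $X_0=\mathbb CP^6\#\overline{\mathbb CP}{}^6$ be the corresponding bundle over $\mathbb CP^5$. Since $X$ is the universal cover of $P\times_{S^1}\mathbb RP^2$, it suffices to show that $X$ is not diffeomorphic to $X_0$.

We use two standard facts about string bordism [Gi, HR, KM]. First, after localization at 3, the only nonzero group $\Omega_j^{\rm String}$ with $j\le9$ odd is $\Omega^{\rm String}_3$. Second, $\Sigma$ represents an element of order three in $\Omega_{10}^{\rm String}\cong\mathbb Z/6$, namely the image of $\pm\beta_1\in\pi_{10}^s$.

*A bordism group.* Let $\Omega$ be the bordism group of closed oriented 10-manifolds $Y$ with a complex line bundle $\xi$ and a string structure on $TY-6\xi$. Then $\Omega=\pi_{10}(M\mathrm{String}\wedge\mathcal T)$. Here $\mathcal T$ is the Thom spectrum of $-6\xi$ over $\mathbb CP^\infty$, normalized to have its Thom class $U$ in degree zero. The bottom cell gives a map $\iota:\Omega_{10}^{\rm String}\to\Omega$.

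We claim that $\iota$ is injective after localization at 3. The spectrum $\mathcal T$ has one cell in each even dimension. Its 3-local 2-skeleton is $S^0\vee S^2$. The attaching map of the 4-cell is detected by the Steenrod power $\mathcal P^1$, and
$$\mathcal P^1U=-6\,c_1(\xi)^2\,U=0\pmod3.$$
So the 4-skeleton is 3-locally a wedge of spheres, and the unit $S^0\to M\mathrm{String}_{(3)}$ extends over it. The obstructions to extending over the 11-skeleton lie in the 3-local string bordism groups of degrees 5, 7 and 9, which vanish. Combining this extension with the multiplication of $M\mathrm{String}$ gives a 3-local left inverse of $\iota$. In particular,
$$2\,\iota[\Sigma]\ne0.\tag{10}$$

*An invariant.* Let $\xi$ denote the hyperplane line bundle on $B$, and also its pullback to $X$. Let $\zeta$ be the vertical tangent bundle of $X\to B$, regarded as a complex line bundle.

The bundle $TB-6\xi$ is stably trivial away from a point, so it is string. Hence so is its pullback $TX-\zeta-6\xi$. Given the orientations, these string structures are unique, because $B$ and $X$ have no odd cohomology.

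The zero set $Y$ of a transverse section of $\zeta$ has normal bundle $\zeta|_Y$. It therefore inherits a string structure on $TY-6\xi$. Its class $I(X)\in\Omega$ does not depend on the section. It is preserved by orientation-preserving diffeomorphisms that match $c_1(\xi)$ and $c_1(\zeta)$.

Take as section the vector field rotating the fibres. It vanishes along the two pole sections, each with index $+1$. Thus
$$I(X)=2[B]=2[\mathbb CP^5]+2\,\iota[\Sigma]=I(X_0)+2\,\iota[\Sigma].\tag{11}$$

*Conclusion.* We have $H^*(X_0)=\mathbb Z[x,y]/(xy,\,x^6+y^6)$. The relation $xy=0$ forces every graded ring automorphism to be a signed permutation of $x,y$.

All signed permutations are induced by diffeomorphisms. Indeed, one can exchange the two halves of the double $X_0$. One can also apply complex conjugation on one half only, because its restriction to the boundary $S^{11}$ lies in $SO(12)$ and is therefore isotopic to the identity.

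Suppose there were a diffeomorphism $X\to X_0$. After composing with a diffeomorphism of $X_0$, it would induce the same map on cohomology as the fibrewise homeomorphism from Section 5. It would then preserve the orientation, $c_1(\xi)$ and $c_1(\zeta)$. So $I(X)=I(X_0)$, contradicting (10) and (11). ∎

## References

[Be] A. Besse, *Einstein Manifolds*, Springer, 1987.

[BM1] R. G. Bettiol, R. A. E. Mendes, *Strongly positive curvature*, arXiv:1403.2117.

[BM2] R. G. Bettiol, R. A. E. Mendes, *Strongly nonnegative curvature*, arXiv:1511.07899.

[Ch] J. Cheeger, *Some examples of manifolds of nonnegative curvature*, J. Differential Geom. 8 (1973), 623–628.

[DHZ] S. Deng, Z. Hu, H. Zhang, *Positive sectional curvature and non-isometric circle actions on a family of eleven-spheres*, arXiv:2609.32680.

[DPR] C. Durán, T. Püttmann, A. Rigas, *An infinite family of Gromoll–Meyer spheres*, Arch. Math. 95 (2010).

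[GG1] F. Galaz-García, *Positive sectional curvature on the exotic 8-sphere and order-three homotopy 10-spheres*, arXiv:2609.38126.

[GG2] F. Galaz-García, *Positive sectional curvature on exotic spheres in infinitely many dimensions*, arXiv:2610.31528.

[Gi] V. Giambalvo, *On ⟨8⟩-cobordism*, Illinois J. Math. 15 (1971).

[HLY] Y.-H. He, Z. Liu, S.-T. Yau, *Positive sectional curvature on all smooth 7-spheres*, arXiv:2609.29426.

[HR] M. Hovey, D. Ravenel, *The 7-connected cobordism ring at p = 3*, Trans. Amer. Math. Soc. 347 (1995).

[Ka] K. Kawakubo, *Inertia groups of low dimensional complex projective spaces and some free differentiable actions on spheres I*, Proc. Japan Acad. 44 (1968).

[KM] M. Kervaire, J. Milnor, *Groups of homotopy spheres I*, Ann. of Math. 77 (1963).

[LLY] K. Liu, Z. Liu, S.-T. Yau, *Strongly positively curved homotopy spheres from quaternionic gluing*, arXiv:2612.01142.

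[Pe] G. Perelman, *Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers*, in *Comparison Geometry*, MSRI Publ. 30 (1997).

[Sp] L. D. Sperança, *Pulling back the Gromoll–Meyer construction and models of exotic spheres*, Proc. Amer. Math. Soc. 144 (2016).
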